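\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title{An expansion to all orders for random bipartite matching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This note extends Parisi's formula for the optimal length of random bipartite matching, as an expansion to all orders in $1/N$, to independent lengths whose density is smooth and positive at the origin. We prove that the average and every higher cumulant have such an expansion. The coefficients are universal polynomials in the derivatives of the density, built from multiple zeta values. For the average we compute them up to order $N^{-2}$.
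\end{abstract}

Random bipartite matching, also called the assignment problem, is one of the few optimisation problems in which the predictions of statistical mechanics can be compared with exact results.

An instance is an $N\times N$ matrix $d$ of nonnegative lengths, and its optimal length is
\[
L(d)=\min_\Pi\sum_{i=1}^N d(i,\Pi(i)),
\]
where $\Pi$ runs over the permutations of $N$ elements. We take the entries independent and identically distributed. Brackets denote the average over the instances, and $\kappa_p(L)$ is the $p$-th cumulant of $L$.

For the flat distribution on $[0,1]$ the replica method predicts
\begin{equation}\label{REP}
\lan L\ran_N=\zeta(2)-\frac{1+2\zeta(3)}{N}+\cdots .
\end{equation}
The computation is due to M\'ezard and Parisi \cite{MP}. Their $1/N$ term, which is the one quoted in \cite{P}, was corrected to (\ref{REP}) by Parisi and Rati\'eville \cite{PR}. Other distributions were treated by the same method in \cite{CDMS}. The limit $\zeta(2)$ was proved by Aldous \cite{A}.

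For the exponential distribution Parisi \cite{P} conjectured that
\begin{equation}\label{PAR}
\lan L\ran_N=\sum_{k=1}^N\frac1{k^2}.
\end{equation}
This was proved by Linusson and W\"astlund \cite{LW} and by Nair, Prabhakar and Sharma \cite{NPS}. W\"astlund extended it to exponential lengths with a rate matrix of rank one \cite{W05} and showed that $N\kappa_2(L)\to4\zeta(2)-4\zeta(3)$ \cite{W10}. Recently he found a recursion for the whole distribution, and suggested that $\kappa_p(L)$ is of order $N^{1-p}$ \cite{W26}. These arguments use the lack of memory of the exponential law. For the flat distribution Mordant \cite{M} has proved a central limit theorem, which describes $L$ on the scale $N^{-1/2}$.

In this note we remove the assumption that the lengths are exponential, and we reach all orders in $1/N$. We assume that $\lan d(1,1)^\alpha\ran<\infty$ for some $\alpha>0$, and that on some interval $[0,\delta]$ the distribution has a $C^\infty$ density $P$. The unit of length is chosen so that $P(0)=1$. It is convenient to use the hazard rate and its derivatives,
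\[
h(x)=\frac{P(x)}{1-\int_0^xP},\qquad h_m=h^{(m)}(0).
\]
Thus $h_1=1+P'(0)$ and $h_2=2+3P'(0)+P''(0)$. For $m\ge1$ we have $h_m=0$ in the exponential case and $h_m=m!$ in the flat case. Let $\cZ$ be the $\mathbb Q$-algebra generated by the multiple zeta values
\[
\zeta(s_1,\dots,s_r)=\sum_{n_1>\dots>n_r\ge1}n_1^{-s_1}\cdots n_r^{-s_r},
\]
where the $s_i$ are positive integers and $s_1\ge2$.

\begin{theorem}\label{T1}
There are polynomials $c_{p,k}\in\cZ[h_1,\dots,h_k]$, the same for all distributions, such that for all $p\ge1$ and $K\ge1$, as $N\to\infty$,
\[
\kappa_p(L)=N^{1-p}\Big(\sum_{k=0}^{K-1}\frac{c_{p,k}}{N^k}+O(N^{-K})\Big).
\]
Every monomial $h_{m_1}\cdots h_{m_r}$ of $c_{p,k}$ has $m_1+\dots+m_r\le k$.
\end{theorem}

\begin{theorem}\label{T2}
The average optimal length is
\begin{align*}
\lan L\ran_N={}&\sum_{k=1}^N\frac1{k^2}-\frac{2h_1}{N+1}\sum_{k=1}^N\frac1{k^3}\\
&+\frac{\big(8\zeta(4)+8\zeta(5)-4\zeta(2)\zeta(3)\big)h_1^2-3\zeta(4)h_2}{N^2}+O(N^{-3}).
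\end{align*}
In particular, for the flat distribution,
\begin{align*}
\lan L\ran_N={}&\zeta(2)-\frac{1+2\zeta(3)}N\\
&+\frac{\frac12+2\zeta(3)+2\zeta(4)+8\zeta(5)-4\zeta(2)\zeta(3)}{N^2}+O(N^{-3}).
\end{align*}
\end{theorem}

The last coefficient is about $5.455$. Theorem \ref{T2} agrees with (\ref{PAR}), proves (\ref{REP}), and goes one order beyond the replica computations. Theorem \ref{T1} shows that no logarithms and no fractional powers of $N$ appear at any order.

Theorem \ref{T1} also shows that $N^{p-1}\kappa_p(L)$ has a limit which does not depend on the distribution. W\"astlund's variance asymptotics therefore holds in our whole class. By the method of moments, so does Mordant's central limit theorem.

The proof starts from the spanning tree which carries the optimal dual variables. The change of variables to this tree, together with the matrix-tree theorem, was used by Mordant \cite{M}. We follow the form given to it by D'Ambrosio \cite[Section 5.2]{DA} for exponential lengths. The main step is to show that the cumulants of $L$, conditioned on the dual variables, are smooth functionals of the empirical distribution of $N$ independent exponential variables. They can then be expanded in the manner of von Mises \cite{vM}. The terms of the expansion are iterated integrals, and this is the origin of the multiple zeta values.

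\medskip

We first dispose of the long entries. Call a quantity \emph{negligible} if it is $O(N^{-K})$ for every $K$. The letter $C$ denotes constants independent of $N$.

\begin{lemma}\label{L1}
Each moment of $L$ is at most $N^C$ for large $N$. Moreover, it is enough to prove the theorems when $h$ is smooth on $[0,\infty)$, satisfies $1/2\le h\le2$, and equals $1$ outside a bounded set.
\end{lemma}

\begin{proof}
The $N$ cyclic shifts use disjoint entries, so
\[
\Pr(L>x)\le\big(N\Pr(d(1,1)>x/N)\big)^N\le(CN^{1+\alpha}x^{-\alpha})^N .
\]
This gives the bound on the moments.

Multiply $h-1$ by a smooth cutoff and decrease $\delta$. We obtain a distribution of the required kind which agrees with the given one on $[0,\delta]$. Couple the two matrices so that corresponding entries coincide whenever one of them is at most $\delta$.

Call an entry short if it is at most $\delta/3$, and let $q>0$ be the probability of this. Outside an event of negligible probability, every row and every column has at least $qN/2$ short entries, and every submatrix with at least $qN/2$ rows and $qN/2$ columns contains one. The first statement is the Chernoff bound. The second fails with probability at most $4^N(1-q)^{q^2N^2/4}$.

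Suppose that these statements hold and that $d(i,\Pi(i))>\delta$. Then there are rows $j,k\ne i$ such that $d(i,\Pi(j))$, $d(j,\Pi(k))$ and $d(k,\Pi(i))$ are short. Using these three entries (only the first and the last if $j=k$) improves $\Pi$. Hence the optimal permutations of both matrices use only entries at most $\delta$, and the two optimal lengths coincide. By the Cauchy--Schwarz inequality their moments differ by negligible amounts, and so do their cumulants.
\end{proof}

From now on $h$ is as in Lemma \ref{L1}. Put $\eps=1/N$ and $z(i,j)=Nd(i,j)$. The hazard rate of $z(i,j)$ is $\eps g$, where $g(x)=h(\eps x)$ for $x>0$ and $g(x)=0$ for $x\le0$. For $y\in\mathbb R^N$ define
\begin{align*}
F(x)&=\exp\Big(-\eps\sum_j\int_{-\infty}^xg(x'-y_j)\,dx'\Big),\\
a_j(y)&=\eps\int g(x-y_j)F(x)\,dx .
\end{align*}
For one row $i$, the probability that $\min_j(z(i,j)+y_j)$ exceeds $x$ is $F(x)$, and the probability that this minimum is attained at $j$ is $a_j(y)$. For $|s|<1/2$ put
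\begin{gather*}
\omega_{jk}(s)=\eps^2\int e^{sx}g(x-y_j)g(x-y_k)F(x)\,dx,\\
\tau(s)=\sum_T\prod_{\{j,k\}\in T}\omega_{jk}(s),\qquad
m(s)=-\int e^{sx}F'(x)\,dx,
\end{gather*}
where $T$ runs over the spanning trees on the set of columns.

\begin{lemma}\label{L2}
The map $a$ is a bijection from the hyperplane $\sum y_j=0$ onto the open simplex of probability vectors. Let $y_j$ be the optimal $z$-length of a matching of the first $N-1$ rows to the columns other than $j$, minus the constant which makes $\sum y_j=0$. Then $a(y)$ is uniformly distributed on the simplex, and
\begin{equation}\label{COND}
\lan e^{sNL}\mid y\ran=m(s)\,\tau(s)/\tau(0).
\end{equation}
\end{lemma}

\begin{proof}
The function $\Phi(y)=\lan\min_j(z(1,j)+y_j)\ran$ of a fixed vector $y$ has gradient $a(y)$. We have $\partial a_j/\partial y_k=\omega_{jk}(0)>0$ for $j\ne k$, and $\sum a_j=1$. So the Hessian of $\Phi$ is minus a weighted Laplacian, and it is negative definite on the hyperplane. For $a^*$ in the open simplex,
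\[
\Phi(y)-a^*\cdot y\le\lan z(1,1)\ran+\min_jy_j-a^*\cdot y,
\]
which tends to $-\infty$ at infinity on the hyperplane. The left side therefore has exactly one critical point there, and $a$ is a diffeomorphism.

In the coordinates $y_j-y_N$ and $a_j$, $j<N$, the absolute Jacobian of $a$ is $\tau(0)$, by the matrix-tree theorem. Hence $(N-1)!\,\tau(0)\,dy$ is a probability measure, and its image under $a$ is uniform.

Now let $y$ be any point of the hyperplane, and let $T$ be a spanning tree whose edges are labelled by the rows $1,\dots,N-1$. Put $x_i=\min_j(z(i,j)+y_j)$. Say that $(y,T)$ \emph{fits} the matrix if, for each $i<N$, this minimum is attained exactly at the two ends of the edge $i$.

Suppose that $(y,T)$ fits. Any matching of the first $N-1$ rows which avoids the column $j$ has length at least
\[
\sum_{i<N}x_i-\sum_{k\ne j}y_k=\sum_{i<N}x_i+y_j .
\]
Equality holds if each row is matched to the end of its edge farther from $j$. So $y$ is the random vector of the statement, and at most one pair fits. Adding the last row gives $NL=\sum_{i\le N}x_i$.

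Fix $T$. The $2N-2$ entries $z(i,j)=x_i-y_j$ at which the minima are attained are linear functions of $y_j-y_N$ and $x_i-y_N$. The determinant is $\pm1$, because the matrix is the reduced incidence matrix of a tree. Integrating over the other entries, we find that $(y,T)$ fits with minima $x_1,\dots,x_{N-1}$ with probability density
\[
\prod_{i<N}\eps^2g(x_i-y_{j_i})g(x_i-y_{k_i})F(x_i),
\]
where $\{j_i,k_i\}$ is the edge $i$. Integrating over the $x_i$ and summing over the labelled trees gives $(N-1)!\,\tau(0)\,dy$. This has total mass one, so almost surely some pair fits, and $a(y)$ is uniform.

Finally, given the first $N-1$ rows, $x_N$ has density $-F'$. Inserting the factor $\prod_ie^{sx_i}$ gives (\ref{COND}).
\end{proof}

By Lemma \ref{L2} we may write $a_j(y)=E_j/\sum_kE_k$, where $E_1,\dots,E_N$ are independent exponential variables of mean one. Put
\[
\mu=\eps\sum_j\delta_{E_j},\qquad \bar E=\int w\,\mu(dw),\qquad B(u)=\int\min(u,w)\,\mu(dw).
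\]
The variable $\bar E$ is independent of $y$. We have $B'(u)=\mu((u,\infty))$ almost everywhere, and the average of $B(u)$ is $b(u)=1-e^{-u}$.

Our next task is to recover $y$ from $\mu$. Define
\[
G(x)=\bar EF(x),\qquad A(x)=\int_0^\infty h(\eps t)G(x+t)\,dt,
\]
so that $A(y_j)=E_j$. The function $R=-A'$ satisfies
\[
R(x)=-\int_0^\infty h(\eps t)G'(x+t)\,dt=G(x)+\eps\int_0^\infty h'(\eps t)G(x+t)\,dt .
\]
The first expression shows that $\rho=G/R$ lies in $[1/2,2]$. In particular $A$ decreases strictly from $\infty$ to $0$. Let $X(u)$ be its inverse, so that $X(E_j)=y_j$.

From now on we regard $G$, $R$ and $\rho$ as functions of $u=A(x)$. We put
\begin{equation}\label{DEL}
\Delta(v,u)=X(v)-X(u)=\int_v^u\frac{dw}{R(w)},\qquad
\lambda(v)=\int g(\Delta(v,w))\,\mu(dw).
\end{equation}
Note that $g(\Delta(v,u))$ vanishes unless $v<u$. Since $G\,dx=-\rho\,du$ and $dG/dx=-\lambda G$, the definitions become
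\begin{align}
G(u)&=\int_0^u\lambda(v)\rho(v)\,dv,\label{EG}\\
R(u)&=G(u)+\int_0^u\eps h'(\eps\Delta(v,u))\rho(v)\,dv,\label{ER}\\
u&=\int_0^ug(\Delta(v,u))\rho(v)\,dv.\label{EU}
\end{align}
In the exponential case the solution is $\rho=1$ and $G=R=B$. In general $B'/2\le\lambda\le2B'$, so
\begin{equation}\label{APR}
B/4\le G\le4B,\qquad B/8\le R\le8B .
\end{equation}

We shall solve these equations by iteration, in a class of functions which we now describe. Let $\ell(u)=1+u+|\log u|$, and let $\Omega$ be the event
\[
\sup_{u>0}|B(u)/b(u)-1|\le N^{-1/4},\qquad\max_j\ell(E_j)\le\log^2N .
\]
Its complement has negligible probability. For the second condition this is a union bound. By the Dvoretzky--Kiefer--Wolfowitz inequality, $\sup_u|B'(u)-e^{-u}|\le N^{-1/3}$ outside an event of negligible probability. The first condition follows by integration, since $B'$ vanishes beyond $\log^2N$.

For a random function $f$ of $r\ge0$ positive variables we write $f=\tO(\eps^K)$ if, on $\Omega$ and for large $N$,
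\[
|f(u_1,\dots,u_r)|\le C\eps^K(\log N)^C\prod_i\ell(u_i)^C\qquad\text{for all }u_1,\dots,u_r .
\]

Let $\cP$ be the $\cZ$-algebra of functions of $u>0$ generated by $t=e^{-u}$, $1/t$, $1/(1-t)$, $\log t$ and the multiple polylogarithms $\sum_{n_1>\dots>n_r\ge1}t^{n_1}n_1^{-s_1}\cdots n_r^{-s_r}$. We use two classical facts about iterated integrals of $dt/t$ and $dt/(1-t)$ (see \cite[Section 5]{Br}):
\begin{itemize}
\item Every element of $\cP$ has a primitive in $\cP$.
\item Near $t=0$ every element of $\cP$ is a polynomial in $\log t$ whose coefficients are meromorphic Laurent series in $t$ over $\cZ$. The same holds near $t=1$, with $1-t$ in place of $t$.
\end{itemize}

A \emph{kernel} is a function on $(0,\infty)^r$ which, for each ordering of its variables (ties allowed), is a finite sum of products $f_1(u_1)\cdots f_r(u_r)$ with $f_i\in\cP$. For $r=0$ it is an element of $\cZ$.

If a kernel is integrable in one of its variables, the integral is again a kernel. To see this, split the range at the other variables and take primitives. The limits at $0$ and $\infty$ exist, so they equal the constant terms of the expansions just described. These constant terms can be taken product by product, and they lie in $\cZ$.

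A kernel is \emph{tame} if its modulus is at most $C\prod\ell(u_i)^C$. A \emph{polynomial statistic} is a finite sum of terms
\[
q\int\varphi(u_1,\dots,u_r,w_1,\dots,w_n)\,\mu(dw_1)\cdots\mu(dw_n),
\]
where $\varphi$ is a tame kernel and $q$ is a monomial in $\eps,\eps h_1,\eps^2h_2,\dots$ The choice of the kernels and of the monomials must not depend on $N$ or on $h$. Every polynomial statistic is $\tO(1)$.

We say that $f$ is \emph{regular to order} $K$ if it differs from a polynomial statistic by $\tO(\eps^K)$. We say that it is \emph{regular} if this holds for all $K$.

Regularity to order $K$ is preserved by sums, products, identification of variables, and integration of a variable against $\mu$. It is also preserved by the three operations which send $f$ to
\begin{equation}\label{OPS}
\frac1{b(u)}\int_0^uf(w)\,dw,\qquad\int_v^u\frac{f(w)}{b(w)}\,dw,\qquad 1_{v<u}\,b(v)\int_v^u\frac{f(w)}{b(w)^2}\,dw,
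\end{equation}
any other variables being parameters. Indeed $b(u)$ is increasing and comparable to $\min(u,1)$, so these operations preserve bounds by powers of $\ell$. Since $b$ and $1/b$ belong to $\cP$, they also send tame kernels to tame kernels.

As a first example, $B/b$ is a polynomial statistic, and on $\Omega$
\[
b/B=\sum_{n<4K}(1-B/b)^n+O(\eps^K).
\]
So $b/B$ is regular. In the same way $1/\bar E$ is regular.

\begin{lemma}\label{L3}
The functions $\rho$, $b/R$, $\Delta$, $g(\Delta)$ and $X$ are regular. Moreover
\begin{equation}\label{ZERO}
\rho=1+\tO(\eps),\qquad g(\Delta(v,u))=1_{v<u}+\tO(\eps),\qquad R/B=1+\tO(\eps).
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{DEL}) and (\ref{APR}), the functions $\rho$, $b/R$ and $\Delta$ are $\tO(1)$, that is, regular to order $0$. This gives the second estimate in (\ref{ZERO}). By (\ref{ER}), the function $S=(R-G)/b$ is $\tO(\eps)$. The identities
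\begin{equation}\label{IT}
\rho=1-S\,\frac bR,\qquad\frac Rb=S+\frac1b\int_0^u\lambda\rho
\end{equation}
give the other two estimates.

Suppose that $\rho$, $b/R$ and $\Delta$ are regular to order $K$. All the derivatives of $h$ are bounded. By Taylor's formula, $g(\Delta(v,u))$ and $1_{v<u}\,\eps h'(\eps\Delta(v,u))$ are regular to order $K+1$, because $\Delta$ enters only through $\eps\Delta$. In these expansions each $h_m$ comes with the factor $\eps^m$. Hence $\lambda$ is regular to order $K+1$.

If one factor of a product is regular to order $K$, and the other is $\tO(\eps)$ and regular to order $K+1$, then the product is regular to order $K+1$. Applying this to (\ref{ER}), we see that $S$ is regular to order $K+1$. By (\ref{IT}) the same is true of $\rho$, and then of $R/b$ and $R/B$. By (\ref{APR}) and (\ref{ZERO}),
\[
\frac bR=\frac bB\sum_{n\le K}\Big(1-\frac RB\Big)^n+\tO(\eps^{K+1}).
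\]
So $b/R$ is regular to order $K+1$. The second operation in (\ref{OPS}) gives the same for $\Delta$, and the induction is complete.

Finally $X(v)=\int\Delta(v,w)\,\mu(dw)$, because $\sum_jX(E_j)=\sum_jy_j=0$.
\end{proof}

By (\ref{COND}), the $p$-th cumulant of $L$ given $y$ is $\eps^{p-1}D_p$, where
\[
D_p=\eps\,\partial_s^p\log\big(m(s)\tau(s)\big)\big|_{s=0}.
\]

\begin{lemma}\label{L4}
For every $p\ge1$ the random variable $D_p$ is regular.
\end{lemma}

\begin{proof}
We have $m(0)=1$, and
\[
m^{(n)}(0)=\frac1{\bar E}\int\mu(dw)\int_0^wX(v)^ng(\Delta(v,w))\rho(v)\,dv
\]
is regular by Lemma \ref{L3}. It remains to treat $\tau$. We can write $\omega_{jk}(s)=\eps^2W_s(E_j,E_k)/\bar E$, where
\[
W_s(u,w)=\int_0^ue^{sX(v)}g(\Delta(v,u))\,g(\Delta(v,w))\,\rho(v)\,dv .
\]
By Lemma \ref{L3} and the first operation in (\ref{OPS}), all the $s$-derivatives of $W_s(u,w)/B(u)$ at $s=0$ are regular. By (\ref{ZERO}),
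\begin{equation}\label{WMIN}
\big(W_0(u,w)-\min(u,w)\big)/B(u)=\tO(\eps).
\end{equation}

On the $N$-dimensional space of functions on $\{E_1,\dots,E_N\}$ define
\begin{align*}
\Lambda_sf(u)&=\frac1{B(u)}\int W_s(u,w)\big(f(u)-f(w)\big)\,\mu(dw),\\
\Gamma f(u)&=f(u)-\int_{w<u}f(w)\,B(w)\Big(\int_w^u\frac{dv}{B(v)^2}\Big)\mu(dw).
\end{align*}
Let $\Lambda_*$ be defined like $\Lambda_s$, with $\min(u,w)$ in place of $W_s(u,w)$. We claim that
\begin{equation}\label{INV}
\Gamma\Lambda_*f=f-\int f\,d\mu .
\end{equation}
Put $I(u)=\int\min(u,w)f(w)\,\mu(dw)$ for $u>0$, so that $\Lambda_*f=f-I/B$. Let $v$ be different from all the $E_j$. In the integral of $B\Lambda_*f$ over $u<v$, the pairs $u,w<v$ cancel by antisymmetry. Therefore
\begin{align*}
\int_{u<v}B\Lambda_*f\,d\mu&=\int_{u<v}\int_{w>v}u\big(f(u)-f(w)\big)\,\mu(dw)\,\mu(du)\\
&=(I-vI')B'-(B-vB')I'=-B^2\,(I/B)',
\end{align*}
where the last line is evaluated at $v$. Divide by $B^2$, integrate in $v$, and use that $I/B=\int f\,d\mu$ near $0$. This gives (\ref{INV}).

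Set $M_s=\Gamma(\Lambda_s-\Lambda_*)$. The operator $1+M_s$ fixes the constants, and by (\ref{INV}) it acts as $\Gamma\Lambda_s$ on functions modulo constants. Now $B\Lambda_s$ is a weighted Laplacian. It maps functions modulo constants to functions of zero sum, and by the matrix-tree theorem its determinant is proportional to $\tau(s)$. The map $\Gamma B^{-1}$ in the opposite direction is invertible by (\ref{INV}), and it does not depend on $s$. Hence $\det(1+M_s)$ equals $\tau(s)$ times a nonzero factor independent of $s$.

It follows that $\partial_s^p\log\tau$ at $s=0$ is a fixed integer combination of traces of products of the operators $(1+M_0)^{-1}M^{(n)}$, where $M^{(n)}=\partial_s^nM_s|_{s=0}$.

Call an operator regular if it has the form
\[
f\mapsto\phi(u)f(u)+\int\psi(u,w)f(w)\,\mu(dw)
\]
with $\phi$ and $\psi$ regular. Such operators form an algebra, and their operator norms for the maximum norm are $\tO(1)$. The trace of such an operator, multiplied by $\eps$, is
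\[
\int\phi\,d\mu+\eps\int\psi(u,u)\,\mu(du),
\]
which is regular. The third operation in (\ref{OPS}) shows that $\Gamma$ is regular. Hence so are $M_0$ and all the $M^{(n)}$.

By (\ref{WMIN}) we have $\|M_0\|=\tO(\eps)$. Thus $(1+M_0)^{-1}$ differs in norm by $\tO(\eps^K)$ from the regular operator $\sum_{n<K}(-M_0)^n$. Since $|\eps\operatorname{tr}M|\le\|M\|$ for every operator $M$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The law of total cumulance \cite{Bri} gives
\begin{equation}\label{TOT}
\kappa_p(L)=\sum_{\{S_1,\dots,S_n\}}\eps^{p-n}\,\kappa\big(D_{|S_1|},\dots,D_{|S_n|}\big).
\end{equation}
Here the sum runs over the partitions of $\{1,\dots,p\}$, and $\kappa$ denotes the joint cumulant.

The moments of each $D_j$ are at most $N^C$, by Lemma \ref{L1}, because $\eps^{j-1}D_j$ is a polynomial in the conditional moments of $L$. Polynomial statistics with no free variables have bounded moments. So the complement of $\Omega$ gives a negligible contribution. By Lemma \ref{L4} we may therefore replace the $D_j$ in (\ref{TOT}) by polynomial statistics, with an error smaller than any prescribed power of $\eps$.

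By multilinearity it remains to consider the joint cumulant of $n$ sums
\[
\eps^{r_i}\sum_{j_1,\dots,j_{r_i}}\varphi_i(E_{j_1},\dots,E_{j_{r_i}}),\qquad i=1,\dots,n,
\]
with tame kernels $\varphi_i$. Expand it, and group the terms according to which of the $r=\sum r_i$ indices coincide. A pattern with $r'$ distinct indices occurs $N(N-1)\cdots(N-r'+1)$ times. Its joint cumulant is an integer polynomial in integrals of tame kernels against $\prod e^{-u_j}du_j$, so it belongs to $\cZ$.

By independence this cumulant vanishes unless the shared indices connect all the $n$ kernels. In that case $r'\le r-(n-1)$. The joint cumulant of the $n$ sums is thus $\eps^{n-1}$ times a polynomial in $\eps$ over $\cZ$.

Substituting in (\ref{TOT}), we find that up to any prescribed power of $\eps$, the quantity $\eps^{1-p}\kappa_p(L)$ is a polynomial over $\cZ$ in $\eps,\eps h_1,\eps^2h_2,\dots$ This polynomial does not depend on the distribution. An asymptotic expansion is unique, and any finite set of values $h_m$ can occur. So the coefficient $c_{p,k}$ of $\eps^k$ does not depend on the order at which we stopped.
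\end{proof}

We now compute the first coefficients of the average.

\begin{proof}[Proof of Theorem \ref{T2}]
By Theorem \ref{T1} it is enough to prove the formula with an error $o(\eps^2)$. The same theorem shows that to this order only $h_1$ and $h_2$ matter, and that $h_2$ enters only through a term $\gamma h_2\eps^2$ with a universal constant $\gamma$. We first find $\gamma$, and then treat a family with arbitrary $h_1$ and with $h_2=h_1^2$.

The last row is matched to the column which minimises $z(N,j)+y_j$. So the conditional average of $z(N,\Pi(N))^r$ given $y$, for the optimal $\Pi$, is $U_r/\bar E$, where
\[
U_r=\int\mu(dw)\int_0^w\Delta(v,w)^r\,g(\Delta(v,w))\,\rho(v)\,dv .
\]
Since $\bar E$ is independent of $y$ and has mean one, symmetry among the rows gives
\begin{equation}\label{MOM}
\Big\lan\sum_id(i,\Pi(i))^r\Big\ran=\eps^{r-1}\lan U_r\ran .
\end{equation}

By (\ref{ZERO}) and the definition of $\Omega$,
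\[
\Delta(v,w)=\log\frac{e^w-1}{e^v-1}+\tO(\eps^{1/4}).
\]
For the measure $e^{-w}dv\,dw$, the set where this logarithm exceeds $x>0$ has mass
\[
\int_0^\infty\frac{\log(1+te^{-x})}{(1+t)^2}\,dt=\frac x{e^x-1}.
\]
This is the limit law of the edge lengths found in \cite{MP,A}. The complement of $\Omega$ is negligible, as before, and so
\[
\lan U_r\ran\to r\int_0^\infty\frac{x^r\,dx}{e^x-1}=r\cdot r!\,\zeta(r+1).
\]

Let $H(x)=\int_0^xh$, and suppose that $h_1=0$. The entries of $d'=H(d)$ are exponential, and
\[
d-d'=-h_2d^3/6+O(d^4)=-h_2d'^3/6+O(d'^4).
\]
If $\Pi$ and $\Pi'$ are optimal for $d$ and $d'$, then
\[
\sum_i(d-d')(i,\Pi(i))\le L(d)-L(d')\le\sum_i(d-d')(i,\Pi'(i)).
\]
Apply (\ref{MOM}) with $r=3,4$ to both matrices. Both bounds have average $-3\zeta(4)h_2\eps^2+o(\eps^2)$. Therefore $\gamma=-3\zeta(4)$.

Now let $h(x)=e^{h_1x}$ near the origin, and put $\theta=\eps h_1$. The functions $h'-h_1h$ and $h-1-h_1H$ vanish near the origin, so they are $O(x^3)$ on $[0,\infty)$. Define
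\[
Y(u)=\log\frac{\bar E}{G(u)}=\frac1\eps\int_{w>u}H(\eps\Delta(u,w))\,\mu(dw).
\]
Equations (\ref{DEL}), (\ref{ER}) and (\ref{EU}) give
\[
R=G+\theta u+b\,\tO(\eps^3),\qquad\lambda=B'+\theta Y+\tO(\eps^3).
\]
On the other hand, (\ref{EG}) gives $\lambda=G'R/G=G'-\theta uY'+\tO(\eps^3)$. Comparing the two expressions for $\lambda$ and integrating, we get
\begin{equation}\label{GOM}
G=B+\theta uY+b\,\tO(\eps^3).
\end{equation}

Let $Q(u)=\int_{w\le u}w\,\mu(dw)=B-uB'$. Then $G-Q=u\lambda+b\,\tO(\eps^3)$ and $\lambda/R=-Y'$. Both $G-Q$ and $Y$ vanish beyond $\max_jE_j$. Using (\ref{EG}) and (\ref{EU}), and integrating by parts twice, we find
\[
U_1=\int X\,d(G-Q)=\int_0^\infty\frac{G-Q}R\,du=\int_0^\infty Y\,du+\tO(\eps^3).
\]

Put $Y_0=\log(\bar E/B)$, so that $Y=Y_0-\log(G/B)$. Since $G/B\ge1/4$, we may expand the logarithm and substitute (\ref{GOM}) twice:
\[
Y=Y_0-\theta\,\frac uB\,Y_0+\theta^2\frac{u^2}{B^2}\Big(Y_0+\frac{Y_0^2}2\Big)+\tO(\eps^3).
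\]
Write the integral over $u$ of the three explicit terms as $V_0-\theta V_1+\theta^2V_2$. The integrands vanish beyond $\max_jE_j$, and below this point $B\ge\eps u$. Hence $V_i\le N^C\max_jE_j$, and the complement of $\Omega$ is again negligible. So (\ref{MOM}) gives
\begin{equation}\label{VS}
\lan L\ran_N=\lan V_0\ran-\theta\lan V_1\ran+\theta^2\lan V_2\ran+o(\eps^2).
\end{equation}

The first two averages can be computed exactly. Change the variable to $\beta=B(u)/\bar E$. The increments of $NB$ between $0$ and the successive ordered $E_j$ are independent exponential variables of mean one. So the values of $\beta$ at the $N-1$ smallest $E_j$ are distributed as $N-1$ ordered uniform points of $[0,1]$, independently of $\bar E$. Let $\nu(\beta)$ be $N$ minus the number of these points below $\beta$. Then $du=N\bar E\,d\beta/\nu(\beta)$, and
\[
V_0=N\bar E\int_0^1\frac{-\log\beta}{\nu(\beta)}\,d\beta,\qquad
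V_1=N^2\bar E\iint_{\beta'<\beta}\frac{-\log\beta}{\beta\,\nu(\beta')\nu(\beta)}\,d\beta'\,d\beta .
\]

In $V_0$ regard $\beta$ as an $N$-th uniform point. Each rank $r$ has probability $1/N$. Given the rank, $\nu(\beta)=N+1-r$ and the average of $-\log\beta$ is $\sum_{i=r}^N1/i$.

In $V_1$ regard $\beta'$ and $\beta$ as two additional uniform points, with ranks $r$ and $l+1$, where $1\le r\le l\le N$. Each such pair of ranks has probability $1/(N(N+1))$. Given the ranks, $\nu(\beta')=N+1-r$ and $\nu(\beta)=N+1-l$. Moreover $\beta$ has the beta distribution with parameters $l+1$ and $N+1-l$, so the average of $-\log\beta/\beta$ is $\frac{N+1}l\sum_{i=l}^N1/i$. Thus
\begin{align*}
\lan V_0\ran&=\sum_{1\le r\le i\le N}\frac1{(N+1-r)\,i},\\
\lan V_1\ran&=\sum_{1\le r\le l\le i\le N}\frac N{(N+1-r)(N+1-l)\,l\,i}
=\frac{2N}{N+1}\sum_{1\le r\le l\le i\le N}\frac1{(N+1-r)\,l\,i}.
\end{align*}
The last step uses partial fractions in $l$ and the symmetry $(r,l,i)\mapsto(N+1-i,N+1-l,N+1-r)$. The depth one case of the identity of Maesaka, Seki and Watanabe \cite[Theorem 1.3]{MSW} states that
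\[
\sum_{1\le n_1\le\dots\le n_s\le N}\frac1{(N+1-n_1)\,n_2\cdots n_s}=\sum_{k=1}^N\frac1{k^s}.
\]
With $s=2$ and $s=3$ it turns $\lan V_0\ran-\theta\lan V_1\ran$ into the first two terms of the theorem.

For $V_2$ only the limit is needed. On $\Omega$ the integral stops before $u=\log^2N$, and we may replace $B$ by $b$ and $\bar E$ by $1$ with an error $\tO(\eps^{1/4})$. Taking $b$ as the variable, we get
\[
\lim\lan V_2\ran=\frac12\int_0^1\log^2(1-b)\,\big(\log^2b-2\log b\big)\Big(\frac1b+\frac1{1-b}+\frac1{b^2}\Big)db .
\]
Let $J_{ij}=\int_0^1|\log b|^i|\log(1-b)|^j\,db/b$. The first two fractions contribute $J_{22}+J_{12}+J_{21}$. For the third we integrate by parts, using $(\log^2b-2\log b)/b^2=-(b^{-1}\log^2b)'$, and obtain $J_{12}+J_{21}$. Expanding $\log(1-b)$ in series and using Euler's evaluations of double zeta values gives
\begin{gather*}
J_{21}=2\zeta(4),\qquad J_{12}=2\zeta(3,1)=\tfrac12\zeta(4),\\
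J_{22}=4\zeta(4,1)=8\zeta(5)-4\zeta(2)\zeta(3).
\end{gather*}
Hence $\lan V_2\ran\to5\zeta(4)+8\zeta(5)-4\zeta(2)\zeta(3)$.

This evaluates (\ref{VS}), where $h_2=h_1^2$. For a general distribution we add $\gamma(h_2-h_1^2)\eps^2$, which gives the first formula of the theorem. The flat case follows from $h_1=1$, $h_2=2$ and
\[
\sum_{k\le N}\frac1{k^2}=\zeta(2)-\eps+\frac{\eps^2}2+O(\eps^3),\qquad\sum_{k\le N}\frac1{k^3}=\zeta(3)+O(\eps^2).\qedhere
\]
\end{proof}

In the exponential case $U_1=V_0$ exactly, so the computation gives back (\ref{PAR}) for every $N$. In general the proofs give a finite procedure for computing each $c_{p,k}$. They do not tell whether the series in Theorem \ref{T1} converge, or whether $c_{p,0}\ne0$ for every $p$. Our estimates are also not uniform in $p$, so they leave open W\"astlund's conjecture \cite{W26} on the complex zeros of the moment generating function.

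\end{document}
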